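\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{tab}[equation]{Table}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\HP{{\mathbb HP}}
\def\CP{{\mathbb CP}}

\title{Degrees of self-maps of $\HP^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{quaternionic projective space, Feder--Gitler conjecture, exponents, Chern classes}
\thanks{2020 {\it Mathematics Subject Classification}: 55S37, 55R35, 55T15.}

\begin{document}
\begin{abstract}
We prove the Feder--Gitler conjecture on self-maps of $\HP^n$ at every odd prime and for every $n$. This determines exactly which odd integers are degrees. At the prime 2 we come within a factor 8 of the conjectured divisibility. We also determine the Chern classes of topological rank 2 bundles on $\CP^n$, apart from one family of discriminants. The proofs factor a power map through weighted projective spaces.
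\end{abstract}
\maketitle

\section{Main results}\label{intro}
Let $B=\HP^\infty=BS^3$. Let $x$ generate $H^2(\CP^\infty)$, and let $u\in H^4(B)$ be the generator which pulls back to $x^2$. A map $f:\HP^n\to B$, or a self-map of $\HP^n$, has {\it degree} $k$ if $f^*u=ku$. We write $\nu_p(-)$ for the exponent of $p$, $\Z_p$ for the $p$-adic integers, and $B_p$ for the $p$-completion of $B$. Maps to $B_p$ have degrees in $\Z_p$.

Let
$$C_m(k)=\frac2{(2m)!}\prod_{i=0}^{m-1}(k-i^2).$$
It was proved in \cite{FG}, using $K$-theory, that the degree of a self-map of $\HP^n$ satisfies
\begin{equation}\label{FG}
C_m(k)\in\begin{cases}\Z&m\text{ odd}\\ 2\Z&m\text{ even}\end{cases}\qquad\text{for }1\le m\le n.
\end{equation}
The Feder--Gitler conjecture asserts the converse. It is known for $n=2$ (\cite{AC}), $n=3$ (\cite{McG2}), $n=4$ and $5$ (\cite{Gr}), and $n=\infty$ (\cite{Su}), and the stable problem was solved in \cite{McG1}. As far as we know, it had not been proved for all $n$ at any prime.

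\begin{thm}\label{main} Let $n\ge2$, and let the integer $k$ satisfy $(\ref{FG})$.
\begin{enumerate}
\item[a.] For every odd prime $p$, there is a map $\HP^n\to B_p$ of degree $k$.
\item[b.] If $k$ is odd, or if $\nu_2(k)\ge2[\log_2n]+4$, then $\HP^n$ has a self-map of degree $k$.
\end{enumerate}
\end{thm}

Thus the conjecture is true at all odd primes, and is true integrally for all odd degrees. We do not settle it completely at 2. For even $k$, (\ref{FG}) forces $\nu_2(k)\ge2[\log_2n]+1$, and so three values of $\nu_2(k)$ remain undecided for each $n\ge6$.

The method also applies to vector bundles. Write $1+c_1x+c_2x^2=(1+\alpha x)(1+\beta x)$. If this is the total Chern class of a rank 2 complex bundle on $\CP^n$, then Schwarzenberger's conditions (\cite{Sch}) hold:
\begin{equation}\label{Sch}
\tbinom\alpha m+\tbinom\beta m\in\Z\qquad\text{for }1\le m\le n.
\end{equation}
The converse was studied for $n\le4$ in \cite{AR}, and for $n=5$ and $6$ in \cite{Sw}, where a further obstruction was found. Some exception is therefore needed in the following result.

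\begin{thm}\label{bundle} Let $n\ge3$, and suppose that $c_1^2-4c_2$ is not of the form $4^a(8b+5)$ with $a\ge1$. Then $\CP^n$ carries a topological rank $2$ complex bundle with Chern classes $c_1,c_2$ iff $(\ref{Sch})$ holds.
\end{thm}

We deduce these theorems from the next two, which are proved in Sections \ref{oddsec} and \ref{twosec}.

\begin{thm}\label{odd} Let $p$ be odd, $a\ge0$, and $k\in\Z_p$. There is a map $\HP^n\to B_p$ of degree $k$ if either
\begin{enumerate}
\item[i.] $\nu_p(k)\ge2a$ and $n<p^a(p+1)/2$, or
\item[ii.] $\nu_p(k)\ge2a+1$ and $n<p^{a+1}$.
\end{enumerate}
\end{thm}

\begin{thm}\label{two} Let $a\ge0$, $n<2^{a+2}$, and $k\in\Z_2$.
\begin{enumerate}
\item[i.] If $\nu_2(k)\ge2a$, there is a map $f:\CP^n\to B_2$ with $f^*u=kx^2$.
\item[ii.] If $\nu_2(k)\ge2a+6$, there is a map $\HP^n\to B_2$ of degree $k$.
\end{enumerate}
\end{thm}

We also need Sullivan's maps.

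\begin{thm}\label{Sull} $($\cite{Su}$)$ The space $B_p$ has a self-map of degree $j^2$ for every unit $j\in\Z_p$, and for every $j\in\Z_p$ if $p$ is odd.
\end{thm}

\begin{proof}[Proof that Theorems \ref{odd}, \ref{two}, and \ref{Sull} imply Theorems \ref{main} and \ref{bundle}]
The fibers of $B\to K(\Z,4)$ and $BU(2)\to K(\Z,2)\times K(\Z,4)$ are simply connected with finite homotopy groups, and so are the products of their $p$-completions. Hence it suffices to realize the given cohomology classes after completing the target at each prime.

For \ref{main}(a), let $p$ be odd, and assume only that $k\in\Z_p$ and $C_m(k)\in\Z_p$ for $m\le n$. If $k$ is a square, use \ref{Sull}. Otherwise $\nu_p(k-i^2)=\min(\nu_p(k),2\nu_p(i))$ for all $i$. In each of the following cases, let $\sigma=\sum_{s=1}^a2m/p^s$.
\begin{itemize}
\item If $\nu_p(k)=2a$, take $m=p^a(p+1)/2$. The product in $C_m(k)$ has exponent $\sigma$, while $\nu_p((2m)!)=\sigma+1$.
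\item If $\nu_p(k)=2a+1$, take $m=p^{a+1}$. The two exponents are $\sigma+1$ and $\sigma+2$.
\end{itemize}
In either case $C_m(k)\notin\Z_p$. Thus $n<m$, and \ref{odd} applies.

For \ref{main}(b), only the prime 2 remains. If $k$ is odd, the condition on $C_2(k)$ gives $k\equiv1$ mod 8, so $k$ is a 2-adic square and \ref{Sull} applies. If $k$ is even, use \ref{two}(ii) with $a=[\log_2n]-1$. To verify the remark following \ref{main}, let $\nu_2(k)\in\{2r-1,2r\}$ with $r\ge1$, and let $m=2^r$. The product in $C_m(k)$ has exponent $\nu_2(k)+2\nu_2((m-1)!)\le2m-2$, and $\nu_2((2m)!)=2m-1$. Hence (\ref{FG}) forces $n<2^r$.

For \ref{bundle}, assume (\ref{Sch}). It says that $(1+T)^\alpha+(1+T)^\beta$ is integral mod $T^{n+1}$. Suppose first that $c_1/2\in\Z_p$, and let $k=j^2=c_1^2/4-c_2$. Multiplication by $(1+T)^{-c_1/2}$ yields
$$(1+T)^j+(1+T)^{-j}=2+\sum_{m\ge1}C_m(k)\Bigl(\frac{T^2}{1+T}\Bigr)^m.$$
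(For integers $j$ this is the expansion of a Chebyshev polynomial, and all coefficients are polynomials in $j$.) Thus $C_m(k)\in\Z_p$ for $2m\le n$. It suffices to find $f:\CP^n\to B_p$ with $f^*u=kx^2$, for we may then apply the completed tensor product $B_p\times K(\Z_p,2)\to BU(2)^\wedge_p$ to $(f,c_1x/2)$.
\begin{itemize}
\item If $p$ is odd, compose $\CP^n\to\HP^{[n/2]}$ with the map obtained above.
\item If $p=2$ and $k$ is a 2-adic square, use $\CP^n\xrightarrow{jx}K(\Z_2,2)\to B_2$.
\item Otherwise $p=2$, and our hypothesis gives $k=4^ak_0$ with $k_0\equiv2$ or $3$ mod 4. For $m=2^{a+1}$, the product in $C_m(k)$ has exponent $2\nu_2((m-1)!)+2a+1=2m-3$, so $C_m(k)\notin\Z_2$. Thus $n<2^{a+2}$, and \ref{two}(i) applies.
\end{itemize}
Finally, let $p=2$ and $c_1$ be odd. The case $m=3$ of (\ref{Sch}) makes $c_2$ even. By Hensel's lemma $\alpha,\beta\in\Z_2$, and we use the sum of two 2-adic line bundles.
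\end{proof}

Our method resembles the way in which Davis (\cite{D}), following \cite{DS}, estimates partial Stirling numbers. A sum over odd $i$ is exchanged for a sum over $i=2i'$. The substitution releases one factor of 2 for each unit of degree, and what remains behaves like a problem of half the length. We use no theorem of \cite{D}, but a similar effect occurs on spaces. The $p$th power map of $\CP^{N-1}$ releases one factor of $p$ for each of its $N$ coordinates. If these are spent one at a time, each kills an obstruction, and $N$ grows to $pN$.

Table \ref{tab1} illustrates this when $p=3$ and $N=4$. We begin with a map of degree $k$ on $\HP^1$ and end with a map of degree $9k$ on $\HP^5$. If $k\equiv2$ mod 3, then (\ref{FG}) shows that one can go no further.

\medskip
\begin{minipage}{5.8in}
\begin{tab}\label{tab1}{Stages of the construction when $p=3$}
\begin{center}
\begin{tabular}{l|ccccc}
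{\rm factors of 3 spent}&$0$&$1$&$2$&$3$&$4$\\
\hline
{\rm coordinates of weight 3}&$4$&$3$&$2$&$1$&$0$\\
{\rm coordinates of weight 1}&$0$&$3$&$6$&$9$&$12$\\
{\rm dimension of top 3-local cell}&$4$&$8$&$12$&$16$&$20$
\end{tabular}
\end{center}
\end{tab}
\end{minipage}

\section{Proof of Theorem \ref{odd}}\label{oddsec}
Throughout this section $p$ is odd. Since $\Omega B\simeq S^3$, Selick's exponent theorem can be stated as follows.

\begin{thm}\label{Sel} $($\cite{Se}$)$ If $i>4$, then $p\cdot\pi_i(B_p)=0$.
\end{thm}

We also use the standard facts that $\pi_i(B_p)=0$ for $4<i\le2p$, and that a self-map of $B_p$ of degree $c$ induces multiplication by $c$ on all homotopy groups. The latter holds because its loop map is homotopic to the $c$th power map of the completed $S^3$.

Let $w=(w_1,\ldots,w_d)$ be a sequence of positive integers, called weights. Let $O(2)$ act on $\C^d$, with $t\in S^1$ sending $(z_i)$ to $(t^{w_i}z_i)$, and a fixed reflection acting by complex conjugation. Put
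$$R(w)=S^{2d-1}/O(2),\qquad R_d=R(1,\ldots,1)=\CP^{d-1}/\text{conjugation}.$$
Note that $R(p,\ldots,p)$ is also $R_d$. A map $f$ from $R_d$ to $B_p$, with $d\ge3$, has degree $k$ if $f^*u$ pulls back to $kx^2$.

Let $z^{[j]}=|z|(z/|z|)^j$, with $0^{[j]}=0$. Applying $z\mapsto z^{[j]}$ to every coordinate defines $\psi^j:R(w)\to R(w)$. Applying $z\mapsto z^{[p]}$ to the $i$th coordinate alone defines
$$\phi_i:R(w)\to R(w_1,\ldots,pw_i,\ldots,w_d).$$
These maps commute, and $\phi_1\cdots\phi_d=\psi^p$ on $R_d$. Precomposition with $\psi^j$ multiplies degrees by $j^2$.

By rotating the last coordinate to be real and nonnegative, we see that $R(w,1)$ is obtained from $R(w)$ by attaching a cone on $S^{2d-1}/\text{conjugation}$. Conjugation has degree $(-1)^d$. Hence, for any $\Z_{(p)}$-module $A$,
\begin{equation}\label{rel}
H^i(R(w,1),R(w);A)=\begin{cases}A&i=2d\text{ and $d$ even}\\0&\text{otherwise.}\end{cases}
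\end{equation}
On this group $\psi^j$ induces multiplication by $j^d$, and $\phi_i$, for $i\le d$, induces multiplication by $p$.

Call $f:R(w)\to B_p$ {\it symmetric} if $f\psi^g\simeq\Psi f$ for some positive integer $g$ which is a primitive root mod $p$ and some self-map $\Psi$ of $B_p$ of degree $g^2$. If $f$ is symmetric, then so is $f\phi_i$.

\begin{lem}\label{ext} Let $f:R(w)\to B_p$, where $w$ has length $d\ge3$.
\begin{enumerate}
\item[i.] If $f=f'\phi_i$ for some $f'$, then $f$ extends over $R(w,1)$.
\item[ii.] If $f$ is symmetric and $d\not\equiv2$ mod $(p-1)$, then $f$ extends over $R(w,1)$.
\item[iii.] If $f$ is symmetric and extends over $R(w,1)$, then it has a symmetric extension.
\end{enumerate}
\end{lem}

\begin{proof} If $d$ is odd, then by (\ref{rel}) all maps and homotopies extend. Let $d$ be even. By (\ref{rel}) there is a single, natural, obstruction $o(f)\in\pi_{2d-1}(B_p)$. In (i), $o(f)=p\cdot o(f')$, which is 0 by \ref{Sel}. In (ii), $g^do(f)=g^2o(f)$, and $g^d-g^2$ is prime to $p$.

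For (iii), let $\mathcal S$ be the set of extensions of $f$ up to homotopy rel $R(w)$. By (\ref{rel}) and \ref{Sel}, it is an affine space over the $\F_p$-vector space $\pi_{2d}(B_p)$. Fix a homotopy $f\psi^g\simeq\Psi f$. Since $\Psi$ is an equivalence, for each $F\in\mathcal S$ there is a unique $\tau F\in\mathcal S$ for which this homotopy extends to a homotopy $F\psi^g\simeq\Psi\circ\tau F$. Naturality of difference classes gives
$$\tau(F+\delta)=\tau F+g^{d-2}\delta.$$
If $g^{d-2}\not\equiv1$ mod $p$, then $\tau$ has a fixed point. Otherwise $\tau$ is a translation, and $\tau^p=1$. In either case $\tau^pF=F$ for some $F$, and then $F\psi^{g^p}\simeq\Psi^pF$. As $g^p$ is again a primitive root mod $p$, this $F$ is symmetric.
\end{proof}

\begin{prop}\label{mult} Let $N\ge3$ and $N\equiv2$ mod $(p-1)$. If $f:R_N\to B_p$ is symmetric, then $f\psi^p$ extends to a symmetric map on $R_{pN}$.
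\end{prop}

\begin{proof} Regard $f$ as a map on $R(p,\ldots,p)$. Suppose that we have reached a symmetric map on a space with $d\equiv2$ mod $(p-1)$ coordinates, the $i$th of which has weight $p$. Precompose with $\phi_i$, which lowers this weight to 1. By \ref{ext}(i) and (iii), the resulting map extends symmetrically over one new coordinate of weight 1. By \ref{ext}(ii) and (iii), it then extends symmetrically over $p-2$ more. There are now $d+p-1$ coordinates, so the step can be repeated.

Do this for $i=1,\ldots,N$. We end with $N+N(p-1)=pN$ coordinates, all of weight 1. On the first $N$ of them the map is $f\phi_1\cdots\phi_N=f\psi^p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{odd}] The ring $H^*(R_d;\Z_p)$ is the subring of $H^*(\CP^{d-1};\Z_p)$ generated by $x^2$. Since $R_3$ is 4-dimensional, maps $R_3\to B_p$ are classified by their degree, which can be any $k\in\Z_p$. They are therefore symmetric, by \ref{Sull}. By \ref{ext}(ii) and (iii), each extends to a symmetric map $f$ on $R_{p+1}$.

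Suppose that $p$ divides $k$. The first Postnikov invariant of $B_p$ is a mod $p$ class of degree $2p+2$ on $K(\Z_p,4)$, and so vanishes on classes divisible by $p$. Hence the $(2p+2)$-dimensional complex $R_{p+2}$ admits a map of degree $k$. Its restriction to $R_{p+1}$ is homotopic to $f$, since $\pi_i(B_p)=0$ for $4<i\le2p$. By \ref{ext}(iii) and (ii), $f$ extends symmetrically over $R_{2p}$.

Both $p+1$ and $2p$ are congruent to 2 mod $(p-1)$. Applying \ref{mult} $a$ times, we obtain maps $R_N\to B_p$ of every degree in $p^{2a}\Z_p$ when $N=p^a(p+1)$, and of every degree in $p^{2a+1}\Z_p$ when $N=2p^{a+1}$.

It remains to pass to $\HP^n$, where $2n<N$. Projecting the Borel construction of $S^\infty$ to the orbit space gives the first of the maps
$$R_\infty\leftarrow BO(2)\to BSO(3)\leftarrow B.$$
All three are isomorphisms in mod $p$ cohomology, and the last has degree 2 on the maximal torus. Thus we get $B\to(R_\infty)^\wedge_p$ pulling $x^2$ back to $4u$. The spaces $R_d$ are simply connected, being built from a point by attaching cones on connected spaces. By (\ref{rel}), $(R_N)^\wedge_p\to(R_\infty)^\wedge_p$ is $(2N-1)$-connected, and so the restriction of our map to $\HP^n$ factors through $(R_N)^\wedge_p$. Compose it with a map of degree $k/4$.
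\end{proof}

\section{Proof of Theorem \ref{two}}\label{twosec}
When $p=2$, one map $\phi_i$ need not kill an obstruction, but it does raise its Adams filtration. The unstable Adams spectral sequence was applied to this problem earlier by Granja (\cite{Gr}). The proof uses the following known results.

Let $H^{s,j}(r)$ denote the $E_2$-term of the mod 2 unstable Adams spectral sequence of $S^r$ in filtration $s$ and stem $j$. It is the homology of the subcomplex $\Lambda(r)$ of the lambda algebra, and for fixed $r$ and $s$ has finite total dimension (\cite{BC}, \cite{Cu}). The 0-stem has basis $\{\lambda_0^s\}$. There are exact sequences
$$H^{s-2,j-r+1}(2r+1)\xrightarrow{P}H^{s,j}(r)\xrightarrow{E}H^{s,j}(r+1)\xrightarrow{H}H^{s-1,j-r}(2r+1)\xrightarrow{P}\cdots,$$
in which $P$ is left multiplication by $d\lambda_r$. Thus $P=0$ if $r=3$, and $HP(\lambda_0^i)=\lambda_0^{i+1}$ if $r$ is even.

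\begin{thm}\label{Ad} $($\cite{Ad}$)$ Let $b(s)=2s-1$, $2s-1$, $2s-2$, $2s-3$ for $s\equiv0,1,2,3$ mod $4$, respectively. The stable group $H^{s,j}(\infty)$ is $0$ if $0<j<b(s)$.
\end{thm}

The ring $H^*(B;\F_2)$ is the free unstable algebra on the module $\langle u,u^2,u^4,\ldots\rangle$, whose loop module is $\widetilde H^*(S^3;\F_2)$. Realizing a minimal resolution of this module gives the following tower.

\begin{thm}\label{MP} $($\cite{MP}, \cite{BC}$)$ The space $B_2$ is the homotopy limit of a tower of principal fibrations $E'_{s+1}\to E'_s$, with $E'_1=K(\Z/2,4)$ and $\pi_4(E'_s)=\Z/2^s$. The fiber of $E'_{s+1}\to E'_s$ is $\prod_{j\ge0}K(H^{s,j}(3),j+4)$.
\end{thm}

\begin{thm}\label{DMW} $($\cite{DMW}$)$ Let $\Sigma_4\subset SO(3)$ be the octahedral group, meeting $O(2)$ in the dihedral group $D_8$ of order $8$. The map from the homotopy pushout of $BO(2)\leftarrow BD_8\to B\Sigma_4$ to $BSO(3)$ is a mod $2$ homology isomorphism.
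\end{thm}

Unstable vanishing lines go back to \cite{Bo} and \cite{Ma}. The constant matters to us, so we prove the form that we need.

\begin{lem}\label{van} Let $N$ be a positive multiple of $4$. If $s\ge N-2$ and $0<j<2N-6$, then $H^{s,j}(3)=0$.
\end{lem}

\begin{proof} Let $m\ge3$ be odd, $j>0$, and $0\ne z\in H^{s,j}(m)$. Suppose that $j<b(s)$. By \ref{Ad}, $z$ has a last nonzero suspension, on $S^r$ say. It equals $P(y)$ for some $y\in H^{s-2,j-r+1}(2r+1)$.

We claim that $y$ lies in a positive stem. If not, then $y=\lambda_0^{s-2}$.
\begin{itemize}
\item If $r$ is even, then $P(y)$ is a suspension, contradicting $HP(y)\ne0$.
\item If $r$ is odd and $s\ge3$, then $y=HP(\lambda_0^{s-3})$, and so $P(y)=0$.
\item If $s=2$, then $j=r-1\ge2=b(2)$.
\end{itemize}
This proves the claim.

Since $b(s-2)+6\ge b(s)$, induction on $s$ now shows that $H^{s,j}(m)=0$ for $0<j<b(s)$ and all odd $m\ge7$. If $m=3$, then $r\ge4$, and applying this result to $y$ gives $j\ge b(s-2)+3$. For $s\ge N-2$, both $b(s)$ and $b(s-2)+3$ are at least $2N-6$.
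\end{proof}

Let $E_s$ be the homotopy pullback of $E'_s\to K(\Z/2^s,4)\leftarrow K(\Z_2,4)$. Then $E_1=K(\Z_2,4)$, so maps to $E_s$ have degrees, and the homotopy limit of the $E_s$ is $B_2$. Killing the 5-dimensional $k$-invariant of $E'_{s+1}\to E'_s$ amounts to pulling back along $K(\Z/2^{s+1},4)\to K(\Z/2^s,4)$. Hence $E_{s+1}\to E_s$ is the principal fibration given by the remaining $k$-invariants. These are mod 2 classes, in the degrees $j+5$ for which $j>0$ and $H^{s,j}(3)\ne0$. For $s=1$, only degree 6 occurs. By \ref{van}, if $4$ divides $N$, then
\begin{equation}\label{lift}
\text{a map to $E_{N-2}$ from a complex of dimension at most $2N-2$ lifts to $B_2$.}
\end{equation}

Let $\Gamma$ be $S^1$ or $O(2)$, and let $N$ be a positive multiple of 4. For $0\le i\le N$, let $\Gamma$ act on $S^\infty$ as in Section \ref{oddsec}, with weight 2 on coordinates $i+1,\ldots,N$ and weight 1 on all others. Let $X_i$ be the orbit space, and $A_i$ the subspace given by the first $N$ coordinates. Thus $X=X_N$ is $\CP^\infty$ or $R_\infty$. The map $\psi^2$ factors as
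$$X=X_N\xrightarrow{\phi_N}X_{N-1}\to\cdots\xrightarrow{\phi_1}X_0\to X,$$
where the last map applies $z\mapsto z^{[2]}$ to all coordinates after the $N$th and takes $A_0$ to $A_N$.

\begin{prop}\label{double} For any $\ell:X\to E_{N-2}$ and $0\le i\le N$, the composite $X_i\to X\to E_{N-2}$ lifts to $E_{N-2+i}$.
\end{prop}

\begin{proof} We first show that $\phi_i:(X_i,A_i)\to(X_{i-1},A_{i-1})$ is 0 in mod 2 cohomology. Let $L$ and $L^2$ denote $\C$ with weights 1 and 2. On quotients, $\phi_i$ is the map
$$(S^L\wedge Y)/\Gamma\to(S^{L^2}\wedge Y)/\Gamma$$
induced by $z\mapsto z^{[2]}$. Here $Y=S^W\wedge S^\infty_+$, where $W$ consists of the other $N-1$ of the first $N$ coordinates, and $S^\infty$ is the sphere in the later ones.

Away from the base point, $S^1$ acts freely on $Y$, and so each nontrivial isotropy group is generated by a reflection. Let $Y_0$ be the subcomplex where the action is not free. The quotient of $S^2$ by a reflection is a disk. By induction over cells, $(S^L\wedge Y_0)/\Gamma$ and $(S^{L^2}\wedge Y_0)/\Gamma$ are therefore acyclic, and we may replace $Y$ by $Y/Y_0$. The actions are then free away from the base point, and the Thom isomorphism applies. Our map has degree 2 on fibers, so it kills the mod 2 Thom class and all of its multiples.

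Now $A_N$ has dimension $2N-2$, so $\ell|A_N$ lifts to $B_2$ by (\ref{lift}). This gives compatible maps $A_i\to B_2$. Suppose that we have a lift $X_{i-1}\to E_{N-3+i}$ agreeing with this map on $A_{i-1}$. The obstructions to lifting one stage further, rel $A_{i-1}$, lie in $H^*(X_{i-1},A_{i-1};\F_2)$. They vanish after precomposition with $\phi_i$, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}(i)] Take $\Gamma=S^1$. The group $H^6(E_1;\F_2)$ is generated by $\operatorname{Sq}^2$ of the fundamental class, and $\operatorname{Sq}^2x^2=0$. Thus there are maps $\CP^\infty\to E_2$ of every degree. Apply \ref{double} $a$ times, with $i=N=4,8,\ldots,2^{a+1}$. We obtain maps $\CP^\infty\to E_{2^{a+2}-2}$ of every degree in $4^a\Z_2$. By (\ref{lift}), their restrictions to $\CP^n$ lift to $B_2$.
\end{proof}

For part (ii), we must pass from $O(2)$ to $SO(3)$. Let $V\subset O(2)$ be the group of diagonal matrices. It is the normal four-group of $\Sigma_4$.

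\begin{lem}\label{desc} A map $h:BO(2)\to E_s$ which is null-homotopic on $BV$ extends, up to homotopy, over $BSO(3)$.
\end{lem}

\begin{proof} Since $E_s$ is 2-complete, by \ref{DMW} it suffices to extend $h|BD_8$ over $B\Sigma_4$. We have $\Sigma_4/V=\Sigma_3$ and $D_8/V=\Sigma_2$. Maps on $B\Sigma_4$ which are null on $BV$ correspond to sections of a fibration over $B\Sigma_3$, whose fiber $M$ is the null component of $\operatorname{Map}(BV,E_s)$. We are given a section over $B\Sigma_2$. The group $\pi_1(M)$ is a finite 2-group, and the higher homotopy groups of $M$ are $\Z_{(2)}$-modules.

The fundamental group of the total space is an extension of $\Sigma_3$ by $\pi_1(M)$, and the given section determines an involution $t$ in it. Together with a conjugate having a different image in $\Sigma_3$, it generates a dihedral group, which contains an element of order 3 inverted by $t$. Thus the splitting over $\Sigma_2$ extends to $\Sigma_3$, and the section extends over the relative 2-skeleton.

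The other obstructions lie in $H^{j+1}(B\Sigma_3,B\Sigma_2;\pi_j(M))$ for $j\ge2$. A $\Z_{(2)}[\Sigma_3]$-module is the sum of its $\Z/3$-invariants and a complement which, as a $\Sigma_2$-module, is induced from the trivial group. Hence restriction from $\Sigma_3$ to $\Sigma_2$ is an isomorphism on cohomology in positive degrees, and these groups are 0.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}(ii)] Take $\Gamma=O(2)$. The transfer of $x^2$ is a class $y\in H^4(R_\infty;\Z)$ which pulls back to $2x^2$. Even multiples of $y$ lift to $E_2$, and so there are maps $R_\infty\to E_2$ of every degree in $4\Z_2$. Let $N=2^{a+2}$. Since $k/16\in4^{a+1}\Z_2$, applying \ref{double} $a$ times gives a map $R_\infty\to E_{N-2}$ of degree $k/16$.

Apply \ref{double} once more, this time with $i=N-1$. Projecting the Borel construction of $S^\infty$ to the orbit space, we obtain
$$BO(2)\to X_{N-1}\to E_{2N-3},$$
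of degree $k/4$ on $\CP^\infty$. The $N$th coordinate still has weight 2, so $V$ fixes the $N$th basis vector of the contractible space $S^\infty$. The composite is therefore null on $BV$, and by \ref{desc} it extends over $BSO(3)$.

Precomposing with $B\to BSO(3)$ gives a map $B\to E_{2N-3}$ of degree $k$. It lifts to $E_{2N-2}$, because $B\to BSO(3)$ is 0 in reduced mod 2 cohomology. Since $4n\le4N-2$, its restriction to $\HP^n$ lifts to $B_2$ by (\ref{lift}), applied with $2N$ in place of $N$.
\end{proof}

\end{document}
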